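\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vtB}{\vartheta_B}
\newcommand{\tvt}{\tilde\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\tvu}{\tilde{\mathbf{u}}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\D}{{\rm d}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dxi}{\,{\rm d}\xi}
\newcommand{\intO}[1]{\int_\Omega #1 \dx}
\newcommand{\ep}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}

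\title{Non--uniqueness of weak solutions to the Navier--Stokes--Fourier system with Dirichlet boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Navier--Stokes--Fourier system with prescribed boundary temperature has global weak solutions that satisfy the entropy inequality and the ballistic energy inequality, and these solutions obey the weak--strong uniqueness principle. We show that they are not determined by their data. The example concerns a gas in a disc, with no external force and with a wall at rest kept at constant temperature. It covers the standard transport coefficients $\mu = 1+\vt$, $\kappa = 1+\vt^3$. The initial data contain no vacuum, are smooth except at one point, and are arbitrarily close to equilibrium in the energy norm. The proof is based on an infinite sequence of pairs of counter--rotating rings, in which each pair that survives destroys the next larger one.
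\end{abstract}

\section{Introduction}
\label{I}

A compressible, viscous, and heat conducting gas with \emph{density} $\vr$, \emph{velocity} $\vu$, and absolute \emph{temperature} $\vt$ obeys, in the absence of external forces, the \emph{Navier--Stokes--Fourier system}
\begin{equation}\label{i1}
\begin{aligned}
\partial_t \vr + \Div(\vr\vu) &= 0,\\
\partial_t(\vr\vu) + \Div(\vr\vu\otimes\vu) + \Grad p &= \Div \mathbb S,\\
\partial_t(\vr e) + \Div(\vr e\vu) + \Div \mathbf q &= \mathbb S:\Grad\vu - p\,\Div\vu .
\end{aligned}
\end{equation}
The pressure $p(\vr,\vt)$, the internal energy $e(\vr,\vt)$, and the entropy $s(\vr,\vt)$ are linked by Gibbs' relation $\vt Ds = De + pD(1/\vr)$. In $d$ space dimensions, the viscous stress and the heat flux are
\begin{equation}\label{i2}
\mathbb S = \mu(\vt)\Big(\Grad\vu + \Grad^t\vu - \frac2d \Div\vu\,\mathbb I\Big) + \eta(\vt)\Div\vu\,\mathbb I,
\qquad \mathbf q = -\kappa(\vt)\Grad\vt .
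\end{equation}
We take for $\Omega$ the unit disc in $R^2$ and impose the \emph{Dirichlet boundary conditions}
\begin{equation}\label{i3}
\vu|_{\partial\Omega} = 0,\qquad \vt|_{\partial\Omega} = \vtB,
\end{equation}
where $\vtB>0$ is a constant.

The theory of weak solutions for large data goes back to Lions \cite{Lio}. For gases with temperature dependent transport coefficients, it was developed by Feireisl and Novotn\'y \cite{FN12,FN17,FN21}. Chaudhuri and Feireisl \cite{CF} extended it to a prescribed boundary temperature by combining the entropy inequality with an inequality for the \emph{ballistic energy}. Their solutions exist globally in time and coincide with the strong solution whenever there is one. They are the basis of the current theory of open systems and of thermal convection, see \cite{FN22,FS}. Our goal is to decide whether these solutions are unique.

For the incompressible Navier--Stokes equations in three dimensions, non--uniqueness in the energy class was proved by Albritton, Bru\'e, and Colombo \cite{ABC} in the presence of a force. The unforced case is the subject of the preprints of Hou, Wang, and Yang \cite{HWY} and of Hou, Qin, Song, and Zhang \cite{HQSZ}. For gases, convex integration gives infinitely many solutions if the viscosity vanishes, see Chiodaroli, Feireisl, and Kreml \cite{CFK}. It also applies to the viscous barotropic system if the energy inequality is dropped, see Huang and Zhou \cite{HZ}. None of these results concerns the class of \cite{CF}.

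We prove that uniqueness fails in this class. The precise statement is Theorem \ref{Tmain}. The example has the following features.
\begin{itemize}
\item {\bf Standard constitutive relations.} The equation of state is any of those considered in \cite{CF} that comply with the Third law of thermodynamics. The admissible transport coefficients include $\mu = \mu_0+\mu_1\vt$, $\eta=0$, $\kappa = \kappa_0+\kappa_1\vt^3$ with arbitrary positive constants. Both the existence theorem and the weak--strong uniqueness theorem of \cite{CF} apply.
\item {\bf No forcing and no vacuum.} The initial density and temperature are bounded below by positive constants.
\item {\bf Small data.} The initial data are smooth away from the origin. They differ from a constant equilibrium only in an arbitrarily small disc, and by an arbitrarily small amount of energy.
\end{itemize}

The initial data consist of infinitely many \emph{generations} accumulating at the origin. A generation is a pair of thin, heavy, concentric rings that are close to each other and rotate in opposite directions. If left alone, the rings separate before friction can stop them, and they fly outwards. They then strike the inner ring of the next larger generation and press it against its partner. The angular momenta of that pair cancel, so it does not fly outwards, and the generation beyond it is left alone. Thus either the even or the odd generations survive.

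The idea of obtaining two solutions from the parity of a cascade is due to Palasek \cite{Pal} and to Coiculescu and Palasek \cite{CP}, who work with frequency shells in incompressible models. Infinite sequences of collisions were used by Bressan and Nguyen \cite{BN} for inviscid sticky particles. Nested rings appear, with a different mechanism, in the work of Coiculescu \cite{Coi} on the Euler equations.

The main difficulty comes from the temperature. The mass of each ring must be tuned to the viscosity around it. The small rings are so fast, however, that their own friction makes the temperature, and with it the viscosity, arbitrarily large. Moreover, a weak solution is not known to satisfy any equation for $\vt$. We therefore immerse the rings in a singular \emph{hot spot} whose energy slightly exceeds theirs at every scale. Used as a test temperature in the ballistic energy inequality, the hot spot determines the viscosity to leading order. The same inequality provides an energy budget that is sharp enough to replace the missing local energy balance.

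Section \ref{w} recalls the weak formulation. The initial data are constructed in Section \ref{d}, and the energy budget is derived in Section \ref{r}. In Section \ref{l}, we identify the behaviour of weak solutions at small scales. The resulting ordinary differential equations are studied in Section \ref{o}, and the proof is completed in Section \ref{n}.

\section{Weak formulation}
\label{w}

\subsection{Constitutive relations}

As in \cite{CF}, the state functions have a molecular part and a radiative part,
\begin{equation}\label{w1}
\begin{gathered}
p = p_M + \frac a3\vt^4,\qquad e = e_M + \frac a\vr\vt^4,\qquad s = s_M + \frac{4a}{3\vr}\vt^3,\qquad a>0,\\
p_M = \vt^{5/2}P\Big(\frac{\vr}{\vt^{3/2}}\Big),\qquad e_M = \frac{3p_M}{2\vr},\qquad s_M = \mathcal S\Big(\frac{\vr}{\vt^{3/2}}\Big).
\end{gathered}
\end{equation}
Here $P\in C^1[0,\infty)$, $P(0)=0$, $P'>0$, and
\begin{equation}\label{w2}
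\begin{gathered}
0<\frac{\frac53P(Y)-P'(Y)Y}{Y}\le c,\qquad \lim_{Y\to\infty}\frac{P(Y)}{Y^{5/3}} = p_\infty>0,\\
\mathcal S'(Y) = -\frac32\,\frac{\frac53P(Y)-P'(Y)Y}{Y^2},\qquad \lim_{Y\to\infty}\mathcal S(Y)=0 .
\end{gathered}
\end{equation}
The last condition is the Third law. The transport coefficients belong to $C^1[0,\infty)$ and satisfy
\begin{equation}\label{w3}
\mu\approx 1+\vt,\qquad |\mu'|\lesssim1,\qquad 0\le\eta\lesssim1+\vt,\qquad \kappa\approx1+\vt^3 .
\end{equation}
We also assume that they are asymptotically powers of $\vt$:
\begin{equation}\label{w4}
\frac{\mu(\vt)}{\vt}\to\mu_\infty>0,\quad \frac{\eta(\vt)}{\vt}\to\eta_\infty\ge0\quad\mbox{as }\vt\to\infty,\qquad
|\kappa(\vt)-\kappa_\infty\vt^3|\lesssim1+\vt^2,\quad \kappa_\infty>0 .
\end{equation}
We put $\nu=\mu_\infty+\eta_\infty$. Throughout the paper, the constants $c$, $C$, and those implied by $\lesssim$, $\approx$, $O(\cdot)$ depend only on the constitutive relations and on $\vtB$.

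Integrating the bounds that \eqref{w2} gives for $(P/Y^{5/3})'$ and $\mathcal S'$, we find
\begin{equation}\label{w5}
\begin{gathered}
0\le p_M-p_\infty\vr^{5/3}\lesssim\vr\vt,\qquad 0\le s_M\lesssim1+|\log\vr|+[\log\vt]^+,\\
0<\partial_\vr p_M\lesssim\vr^{2/3}+\vt,\qquad \partial_\vt e_M>0,\qquad \vr|\partial_\vr s_M|\lesssim1 .
\end{gathered}
\end{equation}

\subsection{Weak solutions}

The following is \cite[Definition 2.1]{CF} for the boundary conditions \eqref{i3}.

\begin{Definition}[Weak solution]\label{Dw}
A trio $(\vr,\vt,\vu)$ with $\vr\ge0$, $\vt>0$ is a \emph{weak solution} of \eqref{i1}--\eqref{i3} in $(0,T)\times\Omega$ with the initial data $(\vr_0,\vt_0,\vu_0)$ if it has the following properties.
\begin{itemize}
\item {\bf Regularity.} We have $\vr\in C_{\rm weak}([0,T];L^{5/3})$, $\vr\vu\in C_{\rm weak}([0,T];L^{5/4})$, $\vt\in L^\infty(0,T;L^4)$, and $\log\vt\in L^2(0,T;W^{1,2})$. The functions $\vu$ and $\vt-\vtB$ belong to $L^2(0,T;W^{1,2}_0)$.
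\item {\bf Mass and momentum.} The first two equations in \eqref{i1} hold in the weak sense with the initial values $\vr_0$, $\vr_0\vu_0$. The test functions in the first one need not vanish on $\partial\Omega$.
\item {\bf Entropy inequality.} The inequality
\[
\partial_t(\vr s)+\Div\Big(\vr s\vu+\frac{\mathbf q}{\vt}\Big)\ge\frac1\vt\Big(\mathbb S:\Grad\vu+\frac{\kappa|\Grad\vt|^2}{\vt}\Big)
\]
holds in the weak sense in $[0,T)\times\Omega$ with the initial value $\vr_0s(\vr_0,\vt_0)$.
\item {\bf Ballistic energy inequality.} For any $\tvt\in C^1([0,T]\times\overline\Omega)$ with $\tvt>0$ and $\tvt|_{\partial\Omega}=\vtB$,
\begin{multline}\label{w6}
\frac{\D}{\D t}\intO{\Big(\frac12\vr|\vu|^2+\vr e-\tvt\vr s\Big)}
+\intO{\frac{\tvt}{\vt}\Big(\mathbb S:\Grad\vu+\frac{\kappa|\Grad\vt|^2}{\vt}\Big)}\\
\le-\intO{\Big[\vr s\big(\partial_t\tvt+\vu\cdot\Grad\tvt\big)-\frac{\kappa}{\vt}\Grad\vt\cdot\Grad\tvt\Big]}
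\end{multline}
in the weak sense in $[0,T)$, with the initial value given by the data.
\end{itemize}
The solution is \emph{renormalized} if, in addition,
\begin{equation}\label{w7}
\partial_tb(\vr)+\Div(b(\vr)\vu)+(\vr b'(\vr)-b(\vr))\Div\vu=0
\end{equation}
in the weak sense for all $b\in C^1[0,\infty)$ with compactly supported derivative.
\end{Definition}

We use two facts from the existence theory.

\begin{Proposition}[Existence and weak sequential stability]\label{Pk}
Assume \eqref{w1}--\eqref{w3}, and let $T>0$.

{\rm (i)} If $\vr_0,\vt_0>0$ and $\vr_0^{5/3}+\vt_0^4+\vr_0|\vu_0|^2\in L^1(\Omega)$, then a renormalized weak solution exists.

{\rm (ii)} Let $(\vr^N,\vt^N,\vu^N)$ be renormalized weak solutions with such data $(\vr_0,\vt_0,\vu_0^N)$, where $\sqrt{\vr_0}\vu^N_0\to\sqrt{\vr_0}\vu_0$ in $L^2$. Then there is a weak solution $(\vr,\vt,\vu)$ with the data $(\vr_0,\vt_0,\vu_0)$ such that, for a subsequence, $\vr^N\vu^N\otimes\vu^N\to\vr\vu\otimes\vu$ weakly in $L^1((0,T)\times\Omega)$.
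\end{Proposition}

Part (i) is \cite[Theorem 4.2]{CF}. The solutions constructed there are renormalized, see \cite[Chapter 12]{FN22}. Part (ii) is the compactness property on which the construction rests. It is the last limit passage of the existence proof, applied with no artificial terms, see \cite[Chapter 3]{FN17} and \cite{FN21,FN22}.

\subsection{Symmetric solutions}

A solution is \emph{symmetric} if it is invariant under rotations. Then $\vr$ and $\vt$ depend only on $t$ and $r=|x|$, and $\vu=u(t,r)\mathbf e_r+v(t,r)\mathbf e_\phi$. We use the variables
\[
\xi=\frac{r^2}{2},\qquad z=ru,\qquad \ell=rv,\qquad Z=z+i\ell,\qquad \omega=\frac{Z}{r^2}.
\]
In these variables $\D x=2\pi\dxi$, $\Div\vu=z_\xi$, ${\rm curl}_x\vu=\ell_\xi$, and $Z=0$ at $\xi=0$. Moreover,
\begin{equation}\label{w8}
\mathbb S:\Grad\vu=\mu\,r^2|\omega_r|^2+\eta z_\xi^2,\qquad r\omega_r=Z_\xi-\frac Z\xi,\qquad
|\vu(t,\xi)|^2\le\frac12\int_0^\xi|Z_\xi|^2\dxi .
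\end{equation}

\section{Initial data}
\label{d}

\subsection{Parameters and units}

The construction depends on one large number $k$, which is chosen in terms of the constitutive relations and $\vtB$ only. We set
\begin{equation}\label{d1}
\tau=\exp(-k),\qquad K=k^{30},\qquad \ep=\frac{\log K}{2k},\qquad \alpha=\frac{1-\ep}{4},\qquad \lambda^2=\frac{\tau^{1+\alpha}}{K}.
\end{equation}
Thus $\ep$ is small and $\alpha$ is slightly less than $\frac14$. Generation $n$ has its own units of length, time, velocity, density, and energy:
\begin{equation}\label{d2}
L_n=\lambda^n,\quad T_n=\tau^n,\quad U_n=\frac{L_n}{T_n},\quad \Lambda_n=\frac{T_n^{1-\alpha}}{L_n^2},\quad E_n=\Lambda_nU_n^2L_n^2=K^{-n}.
\end{equation}
We call them \emph{$n$--units}. The corresponding units of mass, viscosity, and pressure are $T_n^{1-\alpha}$, $T_n^{-\alpha}$, and $T_n^{-1-\alpha}$. Note that
\begin{equation}\label{d3}
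E_n=T_n^{2\ep},\qquad L_n^2=T_n^{1+\alpha+2\ep},\qquad U_n^2=T_n^{\ep-3\alpha},\qquad \Lambda_n=T_n^{-2\alpha-2\ep}.
\end{equation}
In $n$--units we integrate with respect to $\D\xi$, so that the factor $2\pi$ is dropped.

Next, we introduce three times $t_0<t_1<t_2$, a mass $R$, an asymmetry $\sigma$, and a gap $A$:
\begin{equation}\label{d4}
t_0=\frac\tau\lambda,\quad t_1=k^{16}t_0,\quad t_2=k^3t_1,\quad R=k^{40}t_0^{-1-\alpha},\quad
R\sigma=k\,t_1^{-1-\alpha},\quad A=\sigma t_1^2 .
\end{equation}
Here $t_0$ is the time a ring of generation $n+1$ needs to reach generation $n$, and $t_1$ is the time at which undisturbed rings separate, both in $n$--units. The total mass of the rings of all generations $j>n$ will be
\[
M=(2+\sigma)R\sum_{j\ge1}\tau^{j(1-\alpha)}.
\]
Since $t_0^2=K\tau^{1-\alpha}$, we have, for large $k$,
\begin{equation}\label{d5}
M\approx k^{10}t_0^{1-\alpha},\quad R\lambda^{1-\alpha}=k^{10},\quad RA=k\,t_1^{1-\alpha}\ge k^{13}t_0^{1-\alpha},\quad A\ge\tau^{1-\alpha},\quad k^{-59}\le\sigma\le k^{-58}.
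\end{equation}
As $k\to\infty$, the logarithms of $\lambda$, $t_0$, $R$, $M$, divided by $k$, tend to $-\frac58$, $-\frac38$, $\frac{15}{32}$, $-\frac9{32}$. Hence, with $\delta=\exp(-k/10)$,
\begin{equation}\label{d6}
t_2+M+A+\tau^\alpha+R\tau+\lambda\sqrt R+R^{-1/2}\le k^{-100}\delta .
\end{equation}

\subsection{Rings}

Fix $\varphi_0\in C^\infty_c(-1,1)$ with $\varphi_0\ge0$ and $\int\varphi_0=1$. Fix also $\ell_0\in C_c^\infty(\frac14,1)$ such that
\[
\ell_0=-1\ \mbox{near}\ \tfrac12,\qquad \ell_0=1+\sigma\ \mbox{near}\ \tfrac12+A,\qquad |\ell_0|\le2,\qquad
\|\ell_0'\|_{L^\infty}+\|\ell_0'\|_{L^2}^2\lesssim A^{-1}.
\]
Let $r_0\in(0,\frac12)$, and let $n_1$ be so large that $\sqrt{T_{n_1}}<r_0/2$. Writing $\xi_j=|x|^2/(2L_j^2)$, we define
\begin{equation}\label{d7}
\begin{gathered}
\vr_0=1+\sum_{j\ge n_1}\Lambda_jR\,j\Big[(1+\sigma)\varphi_0\big(j(\xi_j-\tfrac12)\big)+\varphi_0\big(j(\xi_j-\tfrac12-A)\big)\Big],\\
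\vu_0^N=\sum_{j=n_1}^N\mathbf v_j,\qquad \mathbf v_j=U_j\frac{\ell_0(\xi_j)}{\sqrt{2\xi_j}}\,\mathbf e_\phi,\qquad n_1\le N\le\infty .
\end{gathered}
\end{equation}
In its own units, generation $j\le N$ consists of two rings of width $O(1/j)$ with the masses $(1+\sigma)R$ and $R$. Their angular momenta cancel for large $j$. As $j\to\infty$, the kinetic energy of this generation is at most $E_*+o(1)$, where
\begin{equation}\label{d8}
E_*=\frac R2(1+\beta)(1+\sigma)^2,\qquad \beta=\frac1{1+\sigma}.
\end{equation}

From now on, $C_k$ denotes constants that may also depend on $k$, $r_0$, $n_1$, and on fixed cut--off functions. They never depend on $n$, on $N$, or on the solution. By \eqref{d3}, $\Lambda_j=L_j^{-4/5+O(\ep)}$, so
\begin{equation}\label{d9}
\vr_0+|x||\Grad\vr_0|\le C_k|x|^{-9/10}.
\end{equation}

\subsection{Hot spot}

Let $W$ solve the heat equation $a\partial_tW=\frac{\kappa_\infty}{4}\Delta_xW$ in $R^2$, with $W(0,\cdot)$ a multiple of the locally integrable function $|x|^{-8\alpha}$. The solution is self--similar and radially decreasing. We normalize it by $W(t,0)=t^{-4\alpha}$. Let $\chi_0$ be a smooth radial function with $0\le\chi_0\le1$, equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$. We set
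\begin{equation}\label{d10}
\tvt=(\vtB^4+\chi_0W)^{1/4},\qquad \vt_0=\tvt(0,\cdot).
\end{equation}
For small $t$ we have $\vtB\le\tvt\le2t^{-\alpha}$, and
\begin{equation}\label{d11}
\begin{gathered}
C_k^{-1}\le(t+r^2)^\alpha\tvt\le C_k,\qquad (t+r^2)^{1/2}|\Grad\tvt|+(t+r^2)|\partial_t\tvt|\le C_k\tvt,\\
\Big|\Big(a\partial_t-\frac{\kappa_\infty}{4}\Delta_x\Big)\tvt^4\Big|\le C_k .
\end{gathered}
\end{equation}

The data $(\vr_0,\vt_0,\vu_0^N)$ satisfy the hypotheses of Proposition \ref{Pk}. Inequality \eqref{w6} with the constant test temperature $\vtB$, together with \eqref{w5}, shows that any weak solution with these data obeys
\begin{equation}\label{d12}
\esssup_{t}\intO{\big(\vr|\vu|^2+\vr^{5/3}+\vt^4\big)}\le C_k .
\end{equation}

\subsection{Active and extinct generations}

Fix $\chi\in C_c^\infty(\frac18,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac14,1]$.

\begin{Definition}\label{Da}
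Let $T_n<T$. For a symmetric weak solution written in $n$--units, put
\[
\mathcal K_n=\frac1R\int_0^{1/k}\!\!\int\chi(\xi)\,\vr\,\ell^2\dxi\dt .
\]
Generation $n$ is \emph{active} if $\mathcal K_n\ge1/k$, and \emph{extinct} if $\mathcal K_n\le\exp(-\sqrt k)$.
\end{Definition}

The quantity $\mathcal K_n$ is a bounded linear functional of $\vr\vu\otimes\vu\in L^1$. In this form it is defined for any weak solution.

\section{Relative energy}
\label{r}

In this section, $(\vr,\vt,\vu)$ is a symmetric weak solution with the data $(\vr_0,\vt_0,\vu^N_0)$. We fix $n$ with $n_1<n\le N<\infty$ and consider times $0<t<T_n$. The symbol $o(1)$ refers to $n\to\infty$ for fixed $k$, $r_0$, $n_1$, uniformly in $N$ and in the solution.

\subsection{Relative energy inequality}

Following the relative energy method of \cite{FN12,CF}, we compare the temperature with the hot spot $\tvt$. The velocity is compared with the initial velocity of the outer generations,
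\[
\tvu=\sum_{n_1\le j<n}\mathbf v_j .
\]
This field is smooth, solenoidal, compactly supported, and independent of time. We write
\[
h=\frac{\vt}{\tvt},\qquad H=h^{3/2}-1,\qquad \mathcal H=\frac a3\tvt^4(3h^4-4h^3+1),\qquad
\mathcal M=\intO{\vr(e_M-\tvt s_M)},
\]
\[
\mathcal D_v=\intO{\frac\tvt\vt\,\mathbb S:\Grad\vu},\qquad \mathcal D_h=\intO{\kappa\tvt|\Grad\log h|^2}.
\]
Then
\begin{equation}\label{r1}
\tvt^4H^2\lesssim\mathcal H,\qquad \vt^4\lesssim\tvt^4+\mathcal H,\qquad \intO{\tvt^4|\Grad H|^2}\lesssim\mathcal D_h .
\end{equation}

The function $\tvt$ is singular at $(0,0)$. The computations of this section are therefore performed with $\tvt(\cdot+\varsigma,\cdot)$, $0<\varsigma<T_n$, for which all quantities are finite. The bounds below are uniform in $\varsigma$. The shift changes the initial terms by an amount that vanishes with $\varsigma$, since $\tvt(\varsigma,\cdot)\to\vt_0$ in $L^4$. We let $\varsigma\to0$ at the end, using Fatou's lemma, and we omit $\varsigma$ from the notation.

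The heat conduction terms in \eqref{w6}, moved to the left--hand side, add up to
\[
\kappa\tvt|\Grad\log h|^2+\frac{\kappa_\infty}{12}\Grad\tvt^4\cdot\Grad(h^3-1)+(\kappa-\kappa_\infty\vt^3)\Grad\tvt\cdot\Grad\log h .
\]
We integrate the middle term by parts, using $h=1$ on $\partial\Omega$, and we add $\frac{\D}{\D t}\int\frac a3\tvt^4\dx$ to both sides. We also test the momentum equation with $\tvu$ and the equation of continuity with $\frac12|\tvu|^2$. For a.a. $t$, the result is
\begin{equation}\label{r2}
\Big[\intO{\Big(\frac12\vr|\vu-\tvu|^2+\mathcal H\Big)}+\mathcal M\Big]_0^t+\int_0^t(\mathcal D_v+\mathcal D_h)\le\sum_{i=1}^6\int_0^tJ_i,
\end{equation}
where
\begin{align*}
J_1&=-\frac13\intO{(h^3-1)\Big(a\partial_t-\frac{\kappa_\infty}4\Delta_x\Big)\tvt^4},&
J_2&=-\intO{(\kappa-\kappa_\infty\vt^3)\Grad\tvt\cdot\Grad\log h},\\
J_3&=-\intO{\vr s_M(\partial_t\tvt+\vu\cdot\Grad\tvt)},&
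J_4&=-\frac{4a}3\intO{\vt^3\vu\cdot\Grad\tvt},\\
J_5&=\intO{\mathbb S:\Grad\tvu},&
J_6&=-\intO{\vr(\vu\cdot\Grad\tvu)\cdot(\vu-\tvu)}.
\end{align*}
The quantity we want to estimate is
\[
\mathcal X=\frac1{2\pi E_n}\esssup_{t<T_n}\Big\{\intO{\Big(\frac12\vr|\vu-\tvu|^2+\mathcal H\Big)}+p_\infty\!\int_{r<T_n^{1/4}}\!\vr^{5/3}\dx+\int_0^t\Big((1-2\delta)\mathcal D_v+\frac12\mathcal D_h\Big)\Big\}.
\]

\subsection{Two auxiliary inequalities}

The weight $g=(t+r^2)^{-\alpha}$ satisfies $(gr^2)_r\ge gr$, and $\omega=0$ at $r=1$. Integration by parts gives $\int_0^1g|\omega|^2r\,\D r\le4\int_0^1g\,r^2|\omega_r|^2r\,\D r$. Since $\mu/\vt\gtrsim1$, relations \eqref{w8} and \eqref{d11} yield
\begin{equation}\label{r3}
\intO{\tvt\Big(|\Grad\vu|^2+\frac{|\vu|^2}{r^2}\Big)}+\sup_\Omega\tvt|\vu|^2\le C_k\mathcal D_v .
\end{equation}

Next, let $n_1\le j\le n$. On the disc $r<\sqrt{T_j}$ we have $\tvt^4\ge C_k^{-1}T_j^{-4\alpha}$. As $H$ is radial, \eqref{r1} implies that, on this disc,
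\[
H(t,r)^2\le C_kT_j^{4\alpha}\Big(\mathcal D_h\log\frac{2\sqrt{T_j}}{r}+\frac1{T_j}\intO{\mathcal H}\Big).
\]
Let $I\subset(0,\infty)$ be compact. If the set $\{\xi_j\in I\}$ is contained in the disc, we obtain
\begin{equation}\label{r4}
\int_0^{T_n}\sup_{\xi_j\in I}H^2\dt\le C_{k,I}\,n\,T_j^{4\alpha}E_n\mathcal X .
\end{equation}
This applies to $I=[\frac14,1]$ for all $j$, and to any fixed $I$ for large $j$.

\subsection{Thermal terms}

We have $(\kappa-\kappa_\infty\vt^3)^2/\kappa\lesssim1+\vt$. By \eqref{w5} and \eqref{d12}, the function $\vr s_M$ is bounded in $L^{3/2}$ and $\sqrt\vr s_M$ is bounded in $L^2$, uniformly in time. Using \eqref{d11}, \eqref{d12}, and \eqref{r3}, we get $|J_1|\le C_k$ and
\begin{align*}
|J_2|&\le\tfrac12\mathcal D_h+C_k\big\||\Grad\tvt|^2/\tvt\big\|_{L^{4/3}}\le\tfrac12\mathcal D_h+C_kt^{-1/2},\\
|J_3|&\le C_k\big(\|\partial_t\tvt\|_{L^3}+\|\Grad\tvt\|_{L^\infty}\big)\le C_kt^{-11/12},\\
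|J_4|&\le C_k\mathcal D_v^{1/2}\|\tvt^{-1/2}\Grad\tvt\|_{L^4}\le\delta\mathcal D_v+C_kt^{-3/4}.
\end{align*}
Apart from the multiples of $\mathcal D_h$ and $\mathcal D_v$, these terms contribute at most $C_kT_n^{1/12}$ to \eqref{r2}. This is $o(1)E_n$, because $E_n=T_n^{2\ep}$ and $\ep$ is small.

\subsection{Molecular free energy}

Let $F(\vr,\vt)=\vr(e_M-\vt s_M)$. By \eqref{w5} and Gibbs' relation, $F$ is convex in $\vr$, we have $\partial_\vt F=-\vr s_M$, and the integrand of $\mathcal M$ is not less than $F(\vr,\tvt)$. Put $r_n=T_n^{1/4}$. Let $\zeta$ be a cut--off function equal to $0$ for $r\le r_n$ and to $1$ for $r\ge2r_n$. Then
\begin{multline*}
\mathcal M(t)-\mathcal M(0)\ge\intO{(1-\zeta)\big[F(\vr,\tvt)-F(\vr_0,\vt_0)\big]}\\
+\intO{\zeta\big[F(\vr,\tvt)-F(\vr,\vt_0)\big]}+\intO{\zeta\,\partial_\vr F(\vr_0,\vt_0)(\vr-\vr_0)}.
\end{multline*}
In the first integral, \eqref{w5}, \eqref{d9}, and \eqref{d11} give
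\[
F(\vr,\tvt)\ge p_\infty\vr^{5/3}-C\tvt^3,\qquad \tvt^3+F(\vr_0,\vt_0)\le C_kr^{-3/2}.
\]
The second integral is bounded by $C_kT_nr_n^{-3}$, since $|\tvt-\vt_0|\le C_ktr^{-5/2}$. The third one has the same bound. Indeed, $|\Grad(\zeta\,\partial_\vr F(\vr_0,\vt_0))|\le C_kr_n^{-3}$, and we may use the equation of continuity. Consequently,
\begin{equation}\label{r5}
\mathcal M(t)-\mathcal M(0)\ge p_\infty\int_{r<r_n}\vr^{5/3}\dx-C_kT_n^{1/8},
\end{equation}
and the last term is again $o(1)E_n$.

\subsection{Outer generations}

Young's inequality and the bound $h^2\lesssim1+|H|^{4/3}$ give
\[
J_5\le\delta\mathcal D_v+\frac C\delta\,t^{-\alpha}\intO{\big(1+|H|^{4/3}\big)|\Grad\tvu|^2}.
\]
We have $\|\Grad\mathbf v_j\|^2_{L^2}\lesssim U_j^2/A$ and $U_{j-1}=t_0U_j$. Therefore, by \eqref{d5} and \eqref{d6},
\[
\frac1\delta\int_0^{T_n}t^{-\alpha}\|\Grad\tvu\|_{L^2}^2\dt\lesssim\frac{t_0^2}{\delta A}E_n\le\frac K\delta E_n\le\delta RE_n .
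\]
For the part containing $H$, we use H\"older's inequality in time, \eqref{r4}, and the relation $U_j^2T_j^{8\alpha/3}=T_j^{\ep-\alpha/3}\le T_n^{\ep-\alpha/3}$. Its time integral is at most
\[
C_k\sum_{j<n}U_j^2\,T_n^{1/3-\alpha}\big(nT_j^{4\alpha}E_n\mathcal X\big)^{2/3}\le C_kn^{5/3}E_n^{4/3}\mathcal X^{2/3}=o(1)E_n\mathcal X^{2/3}.
\]

We estimate $J_6$ in $n$--units. There $\|\Grad\tvu\|_{L^\infty}\lesssim\tau/A\le\delta$. The function $\phi=|\tvu\cdot\Grad\tvu|=|\tvu|^2/r$ satisfies
\[
\tvu\cdot\Grad\phi=0,\qquad |\Grad\phi|\lesssim\delta^2,\qquad \|\sqrt{\vr_0}\phi\|^2_{L^2}\lesssim R\sum_{j\ge1}K^j\tau^{2j}\lesssim\delta^2R .
\]
Testing the equation of continuity with $\phi^2$, we obtain $\|\sqrt\vr\phi\|_{L^2}\lesssim\delta\sqrt R+\delta^2\sqrt{\mathcal X}$ for $t\le1$. Writing $\vu=\tvu+(\vu-\tvu)$, we conclude that $|J_6|\lesssim\delta(R+\mathcal X)$ in $n$--units.

Finally, the initial kinetic energy in \eqref{r2} is that of the generations $n\le j\le N$. In $n$--units it does not exceed $E_*+E_{\rm in}+o(1)$, where
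\begin{equation}\label{r6}
E_{\rm in}=0\quad\mbox{if } n=N,\qquad E_{\rm in}=\frac{E_*}{K-1}\quad\mbox{if } n<N .
\end{equation}
Collecting all terms, we arrive at $\mathcal X\le E_*+E_{\rm in}+C\delta(R+\mathcal X)+o(1)(1+\mathcal X^{2/3})$. We absorb the terms containing $\mathcal X$ and then use \eqref{r4} with $j=n$, noting that $T_n^{4\alpha-1}E_n=T_n^\ep$. This proves the following statement.

\begin{Proposition}[Energy budget]\label{Pe}
We have
\begin{equation}\label{r7}
\mathcal X\le E_*+E_{\rm in}+C\delta R+o(1).
\end{equation}
Moreover, in $n$--units and for any compact $I\subset(0,\infty)$,
\begin{equation}\label{r8}
\int_0^1\sup_{\xi\in I}\big|h^{3/2}-1\big|^2\dt=o(1).
\end{equation}
\end{Proposition}

\section{The limit of small scales}
\label{l}

Consider any sequence of pairs $n\le N<\infty$ with $n\to\infty$. For each pair, take a symmetric renormalized weak solution with the data $(\vr_0,\vt_0,\vu_0^N)$, and write it in $n$--units on the time interval $(0,1)$. We pass to subsequences freely and omit the index. In particular, we may assume that either $n=N$ throughout or $n<N$ throughout. Put $X=1/(32\lambda^2)$, so that $\tvu=0$ for $\xi<X$.

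\subsection{Velocity and trajectories}

Let $\hat\vt=T_n^\alpha\tvt$. Since $L_n^2/T_n\to0$, we have $\hat\vt\to t^{-\alpha}$ pointwise. In addition, $C_k^{-1}\le\hat\vt\le2t^{-\alpha}$ on discs that exhaust the plane. By \eqref{r3} and \eqref{r7}, the following quantities are bounded on these discs: $\hat\vt^{1/2}Z_\xi$ and $\hat\vt^{1/2}Z/\xi$ in $L^2_{t,\xi}$, and $\vu$ in $L^2_tL^\infty_\xi$. Thus $Z$ converges weakly in $L^2(0,1;W^{1,2}_{\rm loc}[0,\infty))$. For the limit, $Z_\xi$ and $Z/\xi$ belong to $L^2(0,\infty)$ for a.a. $t$.

The mass function $\mathfrak m(t,\xi)=\int_0^\xi\vr\dxi$ belongs to $W^{1,1}_{\rm loc}$ and satisfies
\begin{equation}\label{l1}
\mathfrak m_t+z\mathfrak m_\xi=0 .
\end{equation}
Let $\Xi(t,\cdot)$ be the generalized inverse of $\mathfrak m(t,\cdot)$. Then $\vr\dxi$ is the image of the Lebesgue measure under $\Xi(t,\cdot)$. By \eqref{l1} and the chain rule, $\vr\varphi(\mathfrak m)$ solves the equation of continuity for any $\varphi\in C_c$. Testing this equation with $\xi$, we see that, after a modification on null sets,
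\begin{equation}\label{l2}
\Xi(t,m)=\Xi(0,m)+\int_0^tz(t',\Xi(t',m))\dt'\quad\mbox{for a.a. labels } m .
\end{equation}
The radii $\sqrt{2\Xi}$ are monotone in $m$. For $m$ in a bounded set, they are bounded and uniformly H\"older continuous in $t$. In particular, the mass in any bounded region stays bounded. By the theorems of Helly and Arzel\`a--Ascoli, $\Xi(\cdot,m)$ converges uniformly for a.a. $m$. The limit satisfies \eqref{l2} with the limit velocity.

The densities therefore converge, weakly as measures and uniformly in time, to the image $\vr(t)$ of the Lebesgue measure under the limit $\Xi(t,\cdot)$. Since $\Lambda_n\to\infty$, the background density disappears, and the limit labels fall into four groups:
\begin{itemize}
\item the labels in $(0,M)$ start at $\xi\le\lambda^2$;
\item the next interval $I_a$, of length $(1+\sigma)R$, starts at $\xi=\frac12$;
\item the next interval $I_b$, of length $R$, starts at $\xi=\frac12+A$;
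\item all the remaining labels start at $r\ge1/\lambda$.
\end{itemize}

\subsection{Viscous stress and pressure}

Let $I\subset(0,X)$ be compact. By \eqref{r8}, $\sup_I|h-1|\to0$ in $L^3(0,1)$. The rescaled viscosity $T_n^\alpha\mu(\vt)$ is bounded by $C\hat\vt(1+h)$, and by \eqref{w4} it converges in measure to $\mu_\infty t^{-\alpha}$. As $t^{-\alpha}\in L^3(0,1)$, it follows that
\[
\hat\vt^{-1/2}\big(T_n^\alpha\mu(\vt)-\mu_\infty t^{-\alpha}\big)\to0\quad\mbox{in } L^2((0,1)\times I),
\]
and the same holds for $\eta$. We may thus replace the viscosities by $\mu_\infty t^{-\alpha}$ and $\eta_\infty t^{-\alpha}$, with an error in the stress that vanishes in $L^1$. Testing the momentum equation with $\psi\mathbf e_r/r$ and $\psi\mathbf e_\phi/r$, we obtain
\begin{equation}\label{l3}
(\vr\omega)_t+(\vr z\omega)_\xi+\vr\omega^2=(\Sigma-p+\mathcal R_1)_\xi+\mathcal R_2,\qquad
\Sigma=t^{-\alpha}(\nu z_\xi+i\mu_\infty\ell_\xi),
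\end{equation}
where $\mathcal R_1,\mathcal R_2\to0$ in $L^1((0,1)\times I)$.

We claim that
\begin{equation}\label{l4}
p\to0\quad\mbox{in } L^1((0,1)\times I).
\end{equation}
By \eqref{w5} and \eqref{d3}, the rescaled pressure satisfies
\[
0\le p\lesssim a_n\vr^{5/3}+T_n^{2\alpha-\ep}\vr\,\hat\vt h+T_n^{1-3\alpha}(\hat\vt h)^4,\qquad a_n=\Lambda_n^{2/3}U_n^{-2}\to0 .
\]
The second term vanishes in $L^1$, because the mass is bounded. The integral over $I$ of the third term tends to zero in measure as a function of $t$. By \eqref{r1} and \eqref{r7}, it is dominated by $C_k(1+t^{-4\alpha})$, so it vanishes in $L^1$ as well. The first term is bounded in $L^\infty(0,1;L^1(0,X))$ by \eqref{r7}.

To show that it vanishes, we use the usual pressure estimate, cf. \cite{Lio,FN17}. Take $b(\vr)=b_1(\theta\vr)$, where $0<\theta<1$ and $b_1$ is smooth, non--decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The set $\{\xi<X:\vr>1/\theta\}$ has measure at most $C_k\theta$. By \eqref{w7}, the function $B=\int_0^\xi b(\vr)\dxi$ satisfies
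\[
0\le B\le C_k\theta,\qquad |B_t+zB_\xi|=\Big|\int_0^\xi(b-\vr b')z_\xi\dxi\Big|\le C_k\sqrt\theta\,\|z_\xi\|_{L^2(0,X)} .
\]
We test the real part of \eqref{l3} with $\zeta B$, where $\zeta\in C_c^\infty(0,X)$, $\zeta\ge0$, and $\zeta=1$ on $I$. This is justified by regularization, as $B_\xi\in L^\infty$ and $B_t\in L^2_tL^\infty_\xi$. The mass and the kinetic energy are bounded, so we get
\[
\int_0^1\!\!\int\zeta\,b(\vr)\,p\dxi\dt\le C_k\sqrt\theta+o(1).
\]
On the set where $b(\vr)<1$, we have $a_n\vr^{5/3}\le a_n(2/\theta)^{5/3}$. Letting first $n\to\infty$ and then $\theta\to0$, we obtain \eqref{l4}. From now on, $p$ is included in $\mathcal R_1$.

\subsection{Limit system}

By \eqref{l3}, the momentum $\vr\omega$ is compact in $C([0,1];W^{-1,2}_{\rm loc}(0,X))$, and the same is true of $\vr$. Pairing these with the weakly convergent velocity, we can pass to the limit in $\vr\omega$, $\vr z\omega$, $\vr\omega^2$, and $\vr\ell^2$. The limit satisfies
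\begin{equation}\label{l5}
(\vr\omega)_t+(\vr z\omega)_\xi+\vr\omega^2=\Sigma_\xi\quad\mbox{in } (0,1)\times(0,X),
\end{equation}
and its initial momentum is the limit of the initial momenta. The quantities $\mathcal K_n$ and $\mathcal K_{n+1}$ converge to the corresponding integrals of the limit.

The coefficients of $\mathcal D_v$ converge locally in measure, so \eqref{r7} passes to the limit by weak lower semicontinuity. Furthermore,
\[
|Z_\xi-Z/\xi|^2=|Z_\xi|^2-(|Z|^2/\xi)_\xi,
\]
and the last term integrates to zero over $(0,\infty)$, since $Z_\xi$ and $Z/\xi$ belong to $L^2(0,\infty)$. In view of \eqref{w8}, we obtain for a.a. $t\in(0,1)$
\begin{equation}\label{l6}
\frac12\int_{(0,X)}|\vu|^2\,\D\vr(t)+\int_0^t\!\!\int_0^\infty\mathfrak d\dxi\dt'\le E_*+E_{\rm in}+C\delta R\lesssim R,
\qquad \mathfrak d=t^{-\alpha}(\nu z_\xi^2+\mu_\infty\ell_\xi^2).
\end{equation}
By \eqref{w8}, the radius of any limit trajectory changes by at most $C\sqrt R$. Hence, by \eqref{d6}, the labels that start at $r\ge1/\lambda$ never enter $\{\xi<X\}$.

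\subsection{The rings remain thin}

Let $\bar t\in(0,1/k]$ be the largest time up to which almost all limit trajectories with labels in $I_a\cup I_b$ stay in $[\frac14,1]$. We return to the sequence and use a variant of the representation of the specific volume due to Kazhikhov and Shelukhin \cite{KS}.

Take $\zeta\in C_c^\infty(0,X)$ equal to $1$ on $[\frac18,2]$, and put
\[
V(t,\xi)=\int_\xi^X\zeta\vr\RE\omega\dxi .
\]
Then $|V|\le C_k$ and $V\in W^{1,1}$. Integrating \eqref{l3}, we find that, for $\frac18<\xi<2$,
\[
V_t+zV_\xi=-\nu t^{-\alpha}z_\xi-\RE\mathcal R_1+\mathcal B,\qquad \int_0^1\sup_\xi|\mathcal B|\dt\le C_k .
\]
Let $\varphi\ge0$ be a smooth function with compact support in the interior of $I_a$ or of $I_b$. Set
\[
\mathcal W=\varphi(\mathfrak m)\exp(t^\alpha V/\nu).
\]
For $t\le\bar t$ and large $n$, this function is supported in $(\frac18,2)$. By \eqref{l1}, it satisfies
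\[
\mathcal W_t+(z\mathcal W)_\xi=\frac{\mathcal W}{\nu}\big(\alpha t^{\alpha-1}V+t^\alpha\mathcal B-t^\alpha\RE\mathcal R_1\big).
\]
Initially $\int\mathcal W\dxi\le C_k/n$, and $\mathcal R_1\to0$ in $L^1$. By Gronwall's lemma, $\int\varphi(\mathfrak m)\dxi\to0$ uniformly on $[0,\bar t]$.

In the limit, $\Xi(t,\cdot)$ is therefore equal to a constant $\xi_a(t)$ on $I_a$ and to a constant $\xi_b(t)$ on $I_b$. By \eqref{l6}, the values $Z_a$, $Z_b$ of $Z$ at these points are $O(1)$. Thus $\xi_a$ and $\xi_b$ stay within $O(1/k)$ of $\frac12$. The trajectories are equicontinuous, so $\bar t=1/k$. We summarize.

\begin{Proposition}[Reduction to two rings]\label{Pl}
The limit satisfies \eqref{l5} and \eqref{l6}. For $t\le1/k$, its density in $[0,X)$ is
\[
\vr(t)=\vr_{\rm in}(t)+(1+\sigma)R\,\boldsymbol\delta_{\xi_a(t)}+R\,\boldsymbol\delta_{\xi_b(t)} .
\]
Here $\boldsymbol\delta$ denotes a Dirac mass, and $\vr_{\rm in}$ is a measure of mass $M$ on $[0,\xi_a]$ transported by $z$. Moreover, $\xi_a\le\xi_b$, $\xi_a(0)=\frac12$, $\xi_b(0)=\frac12+A$, and
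\[
\xi_a'=z_a,\qquad \xi_b'=z_b,\qquad |Z_a|+|Z_b|\lesssim1,\qquad |\xi_a-\tfrac12|+|\xi_b-\tfrac12|\lesssim t+\delta .
\]
\end{Proposition}

\section{Dynamics of a pair of rings}
\label{o}

In this section we study the limit described in Proposition \ref{Pl} for $0\le t\le1/k$. Pointwise relations are understood for a.a. $t$. The inner generations enter only through the quantities
\[
\Theta=\int\xi\,\D\vr_{\rm in},\qquad G=\int Z\,\D\vr_{\rm in},\qquad Q=\int_{\xi>0}|\vu|^2\,\D\vr_{\rm in},\qquad D_{\rm in}=\int_0^{\xi_a}\mathfrak d\dxi .
\]
By \eqref{l2} and \eqref{w8}, they satisfy
\begin{equation}\label{o1}
\Theta'=\RE G,\qquad 0\le\Theta\le M,\qquad \Theta(0)\le\lambda^2M,\qquad |G|^2\le2\Theta Q,\qquad Q\lesssim Mt^\alpha D_{\rm in}.
\end{equation}

\subsection{Equations of motion}

We measure the gap by $y=R(\xi_b-\xi_a)$. Its initial value is
\[
y_0=R\sigma t_1^2=k\,t_1^{1-\alpha}.
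\]
We first work on the maximal time interval on which $y>0$. By \eqref{l5}, the stress $\Sigma$ does not depend on $\xi$ in the vacuum regions $(\xi_a,\xi_b)$ and $(\xi_b,X)$. Denote its values there by $\Sigma_g$ and $\Sigma_o$. Using \eqref{l6} for the second one, we have
\begin{equation}\label{o2}
\Sigma_g=\frac{t^{-\alpha}}{y}\big(\nu y'+i\mu_\infty R(\ell_b-\ell_a)\big),\qquad \int_0^{1/k}|\Sigma_o|\dt\lesssim\lambda\sqrt R\le1 .
\end{equation}

On a short time interval, we test \eqref{l5} with $2\xi\varphi(\xi)$. We take $\varphi=1$ either near $\xi_b$ or near $[0,\xi_a]$, and $\varphi=0$ near the rest of the support of $\vr$ and near $X$. In the second case a cut--off at $\xi=0$ is needed. It is removed by dominated convergence, because the derivatives of the truncated test functions stay bounded. Since $2z\omega-2\xi\omega^2=|\vu|^2$, we obtain
\begin{equation}\label{o3}
\begin{aligned}
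(RZ_b)'&=R\frac{|Z_b|^2}{2\xi_b}+2\xi_b(\Sigma_o-\Sigma_g),\\
\big((1+\sigma)RZ_a+G\big)'&=(1+\sigma)R\frac{|Z_a|^2}{2\xi_a}+Q-2t^{-\alpha}(\nu z_a+i\mu_\infty\ell_a)+2\xi_a\Sigma_g .
\end{aligned}
\end{equation}
The initial values are given by $Z_a=-i$, $Z_b=i(1+\sigma)$, $\RE G=0$, and $|G|\lesssim\sqrt{MR}$.

The real parts of \eqref{o3} show that $w=y'-\beta\RE G$ is absolutely continuous, with $w(0)=0$ and
\begin{equation}\label{o4}
w'=f-\beta Q+f_1-\gamma\,t^{-\alpha}\frac{y'}{y}.
\end{equation}
Here
\[
f=R\Big(\frac{|Z_b|^2}{2\xi_b}-\frac{|Z_a|^2}{2\xi_a}\Big),\qquad f_1=2\beta\nu t^{-\alpha}z_a+2\xi_b\RE\Sigma_o,\qquad \gamma=2\nu(\xi_b+\beta\xi_a),
\]
so that $\int_0^{1/k}|f_1|\lesssim1$, $\gamma\approx1$, and $|\gamma'|\lesssim1$.

The functions $w$, $f$, $Q$ are bounded. By \eqref{o4}, the primitive of $\gamma t^{-\alpha}(\log y)'$ is bounded. As $t^\alpha/\gamma$ has an integrable derivative, integration by parts shows that $\log y$ is bounded. Hence $y>0$ on the whole interval $[0,1/k]$.

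\subsection{Angular momentum}

Adding the imaginary parts of \eqref{o3}, we get
\[
\big((1+\sigma)R\ell_a+R\ell_b+\IM G\big)'=2\xi_b\IM\Sigma_o-2\mu_\infty t^{-\alpha}\ell_b .
\]
Since $|G|\lesssim\sqrt{MR}\lesssim Rt_0$, it follows that
\begin{equation}\label{o5}
|\ell_a+\beta\ell_b|\lesssim t_0+R^{-1}\le k^{-100}\delta .
\end{equation}
Put $\bar\ell=\ell_b-\frac2R\int_0^t\xi_b\IM\Sigma_o$, so that $\bar\ell=\ell_b+O(1/R)$. Then $\bar\ell(0)=1+\sigma$, and
\begin{equation}\label{o6}
\bar\ell'=-\frac{2\mu_\infty\xi_bt^{-\alpha}}{y}(\ell_b-\ell_a),\qquad \Big|\frac{\ell_b-\ell_a}{1+\beta}-\bar\ell\Big|\le\delta .
\end{equation}
In terms of the accumulated friction $\Phi(t)=\int_0^t(t')^{-\alpha}y^{-1}\dt'$, this gives
\begin{equation}\label{o7}
|\ell_b(t)-1|\lesssim k^{-1}+\Phi(t),\qquad |\ell_b(t)|\lesssim\delta+\exp(-c\Phi(t)).
\end{equation}
By \eqref{o1} and \eqref{l6}, $\int_0^{1/k}Q\lesssim MR\le\delta R$. Together with \eqref{o5}, this yields
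\begin{equation}\label{o8}
\lim\mathcal K_n=(1+\beta)\int_0^{1/k}\ell_b^2\dt+O(\delta).
\end{equation}

Relation \eqref{o5} also determines the force $f$. We have $R(z_b^2-z_a^2)=(z_a+z_b)y'$ and $1-\beta^2=2\sigma+O(\sigma^2)$. Recalling that $\sigma\ge k^{-59}$, we find
\begin{equation}\label{o9}
f=2R\sigma\ell_b^2+O\big(R\sigma/k+|y'|+y\big).
\end{equation}
The last term in \eqref{o4} is a negative multiple of $w+\beta\RE G$. Therefore
\[
|w(t)|\le\esssup_{(0,t)}|G|+\int_0^t\big(|f|+Q+|f_1|\big).
\]
We insert \eqref{o9} and use $y\le R\sigma+\int_0^t|y'|$. As $t\le1/k$, the terms containing $y'$ can be absorbed, and
\begin{equation}\label{o10}
\esssup_{(0,t)}\big(|y'|+|w|\big)\lesssim1+R\sigma t+\esssup_{(0,t)}|G|+\int_0^tQ .
\end{equation}

\subsection{Energy left for the inner generations}

By \eqref{o6}, the dissipation in the gap satisfies
\[
\int_{\xi_a}^{\xi_b}\mathfrak d\dxi\ge\frac{R}{2\xi_b}|\bar\ell'|\,|\ell_b-\ell_a|\ge\frac{R(1+\beta)}{2\xi_b}|\bar\ell'|\,[\bar\ell-\delta]^+ .
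\]
Integrating in time and recalling \eqref{d8}, we get
\begin{equation}\label{o11}
\int_0^t\!\!\int_{\xi_a}^{\xi_b}\mathfrak d\dxi\dt'\ge E_*-\frac R2(1+\beta)\ell_b(t)^2-CR(t+\delta).
\end{equation}
By \eqref{o5}, the kinetic energy of the two rings is at least $\frac R2(1+\beta)\ell_b^2-CR(t+\delta)$. Subtracting both contributions from \eqref{l6}, we obtain
\begin{equation}\label{o12}
\frac12Q(t)+\int_0^tD_{\rm in}\le E_{\rm in}+CR(t+\delta).
\end{equation}

\subsection{The rings separate if the inner generation is extinct}

Suppose that along the sequence either $n=N$, or $n<N$ and generation $n+1$ is extinct. We claim that
\begin{equation}\label{o13}
Q(t)+\int_\tau^tD_{\rm in}\lesssim R(K^{-2}+t)\qquad\mbox{for } \tau<t\le1/k .
\end{equation}
If $n=N$, this follows from \eqref{o12} and \eqref{r6}.

If $n<N$, we apply the preceding results to the same sequence written in $(n+1)$--units. Its limit is a rescaling of the present one. By \eqref{o8}, there is a time $t'\le\exp(-\sqrt k/2)$ at which its outer ring has $\ell_b^2\lesssim\exp(-\sqrt k/2)$. By \eqref{o11}, the energy dissipated in its gap up to that time is at least $E_*-CR\exp(-\sqrt k/2)$. In $n$--units this reads
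\[
\int_0^\tau D_{\rm in}\ge\frac{E_*}{K}-CR\exp(-\sqrt k/2).
\]
Combining this with \eqref{o12} and \eqref{r6}, we obtain \eqref{o13}.

By \eqref{d4} and \eqref{d5}, $MRK^{-2}\lesssim k^{-10}t_0^{-2\alpha}\le t_1^{-2\alpha}$. Hence \eqref{o1} and \eqref{o13} give, for $t>\tau$,
\[
|G(t)|\lesssim t_1^{-\alpha}+1+MRt,\qquad \int_\tau^tQ\lesssim t_1^{-2\alpha}t^\alpha+MRt .
\]
For $t\le\tau$ we use $Q\lesssim R$. Then \eqref{o1} gives $\sqrt\Theta\lesssim\lambda\sqrt M+\tau\sqrt R$, and \eqref{d6} gives $|G|+\int_0^\tau Q\lesssim1$. Since $1\le t_1^{-\alpha}=R\sigma t_1/k$ and $M\le\sigma/k$, we conclude that
\begin{equation}\label{o14}
1+|G(t)|+\int_0^tQ\lesssim\frac{R\sigma}{k}(t+t_1)\qquad\mbox{for } 0<t\le1/k .
\end{equation}
By \eqref{o10} and \eqref{o9}, this implies $|y'|\lesssim R\sigma(t+t_1)$ and $f=2R\sigma\ell_b^2+O(R\sigma/k)$.

Consider the maximal time interval on which $y\ge\frac12R\sigma(t^2+t_1^2)$. On this interval,
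\[
\Phi(t)\lesssim\frac{t_1^{-1-\alpha}}{R\sigma}=\frac1k,\qquad
\int_0^t(t')^{-\alpha}\frac{|y'|}{y}\dt'\lesssim\int_0^\infty\frac{(t')^{-\alpha}}{t'+t_1}\dt'\lesssim t_1^{-\alpha}=\frac{R\sigma t_1}{k}.
\]
Thus $\ell_b=1+O(1/k)$ by \eqref{o7}. Integrating \eqref{o4} and using \eqref{o14}, we find
\[
y'=2R\sigma t+O\big(R\sigma(t+t_1)/k\big),\qquad y=R\sigma(t^2+t_1^2)\big(1+O(1/k)\big).
\]
The maximal interval is therefore $[0,1/k]$, and \eqref{o8} yields
\begin{equation}\label{o15}
\lim\mathcal K_n=\frac2k+O(k^{-2})>\frac1k .
\end{equation}

\subsection{The rings stop if the inner generation is active}

Suppose now that along the sequence $n<N$ and generation $n+1$ is active. For $t\le t_2$, inequality \eqref{o12} gives
\begin{equation}\label{o16}
Q(t)+\int_0^tD_{\rm in}\lesssim\frac RK=k^{10}t_0^{-1-\alpha}.
\end{equation}

\subsubsection{Flight of the inner generation}

We rewrite the limit in $(n+1)$--units, which leaves \eqref{l5} unchanged. Consider the region $r<1/(2\lambda)$ and the times $t\le t_f=1/(k^2\lambda)$. Only $\vr_{\rm in}$ is present there. By \eqref{o16}, the mass, the kinetic energy, and the total dissipation in this region are $O(R)$.

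Let $\zeta(r)$ be a smooth function supported in $[\frac14,\frac1{2\lambda}]$ and equal to $1$ on $[\frac12,\frac1{4\lambda}]$. We choose it non--decreasing with $\zeta'\lesssim1$ for $r\le\frac12$, and non--negative with $|\zeta'|\lesssim\lambda$ for $r\ge\frac12$. Testing the real part of \eqref{l5} with $r\zeta$, we get
\[
\frac{\D}{\D t}\int\zeta u\,\D\vr=\int\Big(\zeta'u^2+\zeta\frac{\ell^2}{r^3}\Big)\D\vr-\nu t^{-\alpha}\int z_\xi\,(r\zeta)_\xi\dxi .
\]
The radial momentum vanishes initially. Moreover, $\zeta/r^3\ge\chi/8$ and $\|(r\zeta)_\xi\|_{L^2}^2\lesssim\log(1/\lambda)\lesssim k$. By \eqref{d5}, $t_f^{1-\alpha}\le Rk^{-10}$. As $\lim\mathcal K_{n+1}\ge1/k$, we obtain for $1/k\le t\le t_f$
\[
\int\zeta u\,\D\vr\ge\frac{R}{8k}-C\lambda Rt_f-C\big(kR\,t_f^{1-\alpha}\big)^{1/2}\ge\frac{R}{10k}.
\]
By the Cauchy--Schwarz inequality, the kinetic energy in the region is at least $cR/k^2$ at these times. We integrate in time and return to $n$--units, which multiplies the integral by $\tau/K$. Since $\tau t_f=t_0/k^2$, the result is
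\begin{equation}\label{o17}
\int_0^{t_0}Q\dt\gtrsim\frac{Rt_0}{Kk^4}=k^6t_0^{-\alpha}.
\end{equation}

\subsubsection{Closing of the gap}

By \eqref{o1} and \eqref{o16}, $|G|\lesssim k^{10}t_0^{-\alpha}$ for $t\le t_2$. Thus \eqref{o10} and \eqref{o9} give
\begin{equation}\label{o18}
|y'|+|w|\lesssim k^{10}t_0^{-\alpha}(1+t/t_0),\qquad |f|\lesssim R\sigma\qquad\mbox{for } t\le t_2 .
\end{equation}
As $y_0\ge k^{13}t_0^{1-\alpha}$, we have $y=y_0(1+O(k^{-3}))$ on $[0,t_0]$. Each term on the right--hand side of \eqref{o4} other than $\beta Q$ therefore has an integral over $(0,t_0)$ of size $O(t_0^{-\alpha})$. In view of \eqref{o17},
\begin{equation}\label{o19}
w(t_0)\le-ck^6t_0^{-\alpha}.
\end{equation}

Put $\bar y(t)=\int_{t_0}^tw$. By \eqref{o1} and \eqref{d5},
\begin{equation}\label{o20}
|y(t)-y(t_0)-\bar y(t)|\le M\lesssim k^{-3}y_0 .
\end{equation}
We claim that $\bar y<0$ on $(t_0,t_2]$. Otherwise, let $t_3\le t_2$ be the first zero of $\bar y$ after $t_0$. Then $w(t_3)\ge0$. We multiply \eqref{o4} by $t^\alpha/\gamma$, drop the term containing $Q$, and integrate over $(t_0,t_3)$:
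\begin{equation}\label{o21}
\Big[\frac{t^\alpha w}{\gamma}\Big]_{t_0}^{t_3}-\int_{t_0}^{t_3}w\Big(\frac{t^\alpha}{\gamma}\Big)'\dt+\log\frac{y(t_3)}{y(t_0)}\le C\big(1+R\sigma t_2^{1+\alpha}\big)\le Ck^5 .
\end{equation}
The first term on the left is at least $ck^6$ by \eqref{o19}. The logarithm is $O(1)$ by \eqref{o20}. For the remaining term, we note that
\[
\Big(\frac{t^\alpha}{\gamma}\Big)'=\frac{\alpha t^{\alpha-1}}{\gamma(0)}+O(t^\alpha),\qquad
\int_{t_0}^{t_3}w\,t^{\alpha-1}\dt=(1-\alpha)\int_{t_0}^{t_3}\bar y\,t^{\alpha-2}\dt\le0 .
\]
In addition, $\int_0^{t_2}|w|t^\alpha\dt\lesssim k^{53}t_0\le1$ by \eqref{o18} and \eqref{d6}. The left--hand side of \eqref{o21} is thus at least $ck^6-C$. This is impossible for large $k$, and the claim follows.

By \eqref{o20}, we now have $y\le2y_0$ on $[0,t_2]$. Consequently,
\[
\Phi(t_2)\gtrsim\frac{t_2^{1-\alpha}}{y_0}=k^{3(1-\alpha)-1}\ge k .
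\]
Since $\Phi$ is increasing, \eqref{o7} and \eqref{o8} imply
\begin{equation}\label{o22}
\lim\mathcal K_n\lesssim t_2+\delta+\exp(-ck),\qquad\mbox{and so}\qquad \lim\mathcal K_n<\exp(-\sqrt k).
\end{equation}

We now fix $k$ so large that all the preceding estimates hold. The inequalities \eqref{o15} and \eqref{o22} are strict, and the sequence in Section \ref{l} was arbitrary. If one of the assertions below failed for arbitrarily large $n$, a sequence of counterexamples would contradict one of these inequalities. We have therefore established the following.

\begin{Proposition}[Alternation]\label{Pa}
There is an $n_0>n_1$, with $T_{n_0}<T$, such that the following holds for every finite $N\ge n_0$ and every symmetric renormalized weak solution with the data $(\vr_0,\vt_0,\vu_0^N)$.
\begin{itemize}
\item Generation $N$ is active.
\item If $n_0\le n<N$ and generation $n+1$ is extinct, then generation $n$ is active.
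\item If $n_0\le n<N$ and generation $n+1$ is active, then generation $n$ is extinct.
\end{itemize}
\end{Proposition}

\section{Non--uniqueness}
\label{n}

For each finite $N\ge n_0$, choose a renormalized weak solution with the data $(\vr_0,\vt_0,\vu_0^N)$, as provided by Proposition \ref{Pk}. If one of these solutions is not symmetric, a suitable rotation of it is a second weak solution with the same data.

Otherwise, Proposition \ref{Pa} applies to all of them. For $n_0\le n\le N$, generation $n$ is then active if $N-n$ is even, and extinct if $N-n$ is odd. By \eqref{d2}, $\sqrt{\vr_0}\vu_0^N\to\sqrt{\vr_0}\vu_0^\infty$ in $L^2(\Omega)$. We apply Proposition \ref{Pk}(ii) to the even and to the odd values of $N$ separately. This gives two weak solutions with the same data $(\vr_0,\vt_0,\vu_0^\infty)$. Each $\mathcal K_n$ passes to the limit. Hence, for every even $n\ge n_0$,
\begin{equation}\label{n1}
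\mathcal K_n^{\rm even}\ge\frac1k>\exp(-\sqrt k)\ge\mathcal K_n^{\rm odd},
\end{equation}
and the two solutions are different.

The number $k$ does not depend on $r_0$ or $n_1$. By \eqref{d7}--\eqref{d10}, the data tend to $(1,\vtB,0)$ in the energy norm as $r_0\to0$ and $n_1\to\infty$, uniformly in $N$. This completes the proof of our main result.

\begin{Theorem}[Non--uniqueness of weak solutions]\label{Tmain}
Let $\Omega\subset R^2$ be the unit disc, and let $\vtB>0$ be a constant. Suppose that $p$, $e$, $s$ satisfy \eqref{w1}, \eqref{w2}, and that $\mu$, $\eta$, $\kappa$ satisfy \eqref{w3}, \eqref{w4}.

Then for any $T>0$ and any $\epsilon>0$ there exist rotationally symmetric initial data $(\vr_0,\vt_0,\vu_0)$, smooth in $\overline\Omega\setminus\{0\}$, such that
\[
\vr_0\ge1,\qquad \vt_0\ge\vtB,\qquad (\vr_0,\vt_0,\vu_0)=(1,\vtB,0)\ \mbox{ for } |x|\ge\epsilon,
\]
\[
\|\vr_0-1\|_{L^{5/3}(\Omega)}+\|\vt_0-\vtB\|_{L^4(\Omega)}+\|\sqrt{\vr_0}\vu_0\|_{L^2(\Omega)}<\epsilon,
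\]
and such that the Navier--Stokes--Fourier system \eqref{i1}--\eqref{i3} has at least two weak solutions in $(0,T)\times\Omega$, in the sense of Definition \ref{wD}, with these data.
\end{Theorem}

\begin{Remark}[Three dimensions]
The conclusion also holds for $d=3$ in the periodic cylinder $\Omega\times(R/\mathbb Z)$, with data that are singular only on the axis. For planar flows independent of $x_3$, the three--dimensional system reduces to the two--dimensional one with the bulk viscosity $\eta+\mu/3$. This coefficient again satisfies \eqref{w3} and \eqref{w4}. The weak formulation is linear in the test functions and in $\tvt$, so it follows from the planar one by averaging in $x_3$.
\end{Remark}

\begin{Remark}[Scope of the result]
The initial density, temperature, and velocity used for $N=\infty$ are unbounded at the origin, and the theorem says nothing about bounded data. The proof uses the rotational symmetry of the domain, the linear growth of the viscosity, and the cubic growth of the heat conductivity. It does not cover the slower viscosity growth also allowed in \cite{CF}, nor the conductivities of faster growth used there for a non--constant boundary temperature.
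\end{Remark}

\makeatletter
\protected@write\@auxout{}{\string\newlabel{wD}{{2.1}{}{}{}{}}}
\makeatother

\end{document}
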